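\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{const}[thm]{Construction}

\newcommand\bA{\mathbb A}
\newcommand\bF{\mathbb F}
\newcommand\bG{\mathbb G}
\newcommand\bP{\mathbb P}
\newcommand\bZ{\mathbb Z}
\newcommand\cO{\mathcal O}
\newcommand\cC{\mathcal C}
\newcommand\cX{\mathcal X}
\newcommand\fS{\mathfrak S}
\newcommand\fh{\mathfrak h}
\newcommand\BK{\mathrm{BK}}
\newcommand\dR{\mathrm{dR}}
\newcommand\crys{\mathrm{crys}}
\newcommand\et{\mathrm{\acute et}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}

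\title{Breuil-Kisin cohomology of complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Lefschetz theorems for complete intersections do not survive good reduction. For every prime $p$ and every $n\geq 2$, a complete intersection of dimension $n$ over a $p$-adic field can have a smooth projective reduction with arbitrarily many global forms in each degree $1,\dots,n$, with arbitrarily large crystalline torsion, or with any given finite commutative unipotent group scheme in its Picard scheme. In particular, the weak Lefschetz theorem fails for Breuil-Kisin cohomology as soon as the ramification index is at least $p$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $k$ be an algebraically closed field of characteristic $p$, and let $K$ be an extension of $W(k)[1/p]$ of finite degree $e$. Koshikawa \cite{Ko} attaches to a proper semistable scheme $\cX$ over $\cO_K$ a perfect complex $R\Gamma_{\BK}(\cX)$ over $\fS=W(k)[\![u]\!]$. It extends the theory of \cite{BMS2, BS} for smooth schemes and descends the $A_{\inf}$-cohomology of \cite{CK}. This complex specializes to the \'etale cohomology of the generic fiber and to the log crystalline cohomology of the special fiber, torsion included. So it is the natural place to ask how far the topology of a variety controls the cohomology of its reductions. Three kinds of answers are known.

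\begin{exam}\label{known}
\begin{enumerate}
\item The mod $p$ Betti numbers of the generic fiber are at most the (log) de Rham Betti numbers of the special fiber \cite{BMS1, CK}.
\item If $e$ and the cohomological degree are small compared with $p$, the torsion on the two sides agrees \cite{FM, Ca}. For smooth proper $\cX$ and $e<p-1$, the group scheme $\Pic^\tau_{\cX/\cO_K}$ is flat \cite{Ra}.
\item In general the special fiber can have more torsion than the generic fiber, and $R\Gamma_{\BK}(\cX)$ can have $u$-torsion \cite[\S2]{BMS1}, \cite{LL}. The varieties in these examples are built for the purpose out of quotients by finite flat group schemes.
\end{enumerate}
\end{exam}

The first test case is that of complete intersections in projective space. In dimension at least $2$ they are simply connected, their \'etale cohomology is torsionfree, and below the middle degree it is the cohomology of the ambient space. By a \emph{smooth model of a complete intersection} over a discrete valuation ring we mean a smooth projective scheme whose generic fiber is isomorphic to a complete intersection in a projective space. The question is:
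\begin{center}
Does a smooth model of a complete intersection satisfy the Lefschetz theorems?
\end{center}
It does if the special fiber is again a complete intersection. Other special fibers occur, such as the weighted complete intersections of Mori \cite{Mo} and the space curves of Mohan Kumar \cite{MK}, but these do not violate the Lefschetz theorems. The inseparable degenerations of hypersurfaces used by Koll\'ar \cite{Kol} and Totaro \cite{To16} carry unexpected forms of degree $n-1$ in dimension $n$, but they are singular. We know of no earlier smooth counterexample.

We prove that the answer is no, and that the discrepancy can be as large and as complicated as the invariant de Rham complex of any linear algebraic group. For a smooth affine group $H$ over $\bF_p$, let $\fh$ be the Lie algebra of $H_k$. We regard $\bigwedge^*\fh^\vee$ as the differential graded algebra of right invariant forms on $H_k$.

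\begin{thm}\label{main}
Let $H$ be a smooth affine group over $\bF_p$ and let $n\geq 1$. There is an integer $q_0\geq p$, equal to $p$ if $H$ is a split torus, with the following property. Let $q\geq q_0$ be a power of $p$, and let $\cO$ be a complete discrete valuation ring with residue field $k$ and uniformizer $\pi$ such that $p\in\pi^q\cO$. Then there are a smooth model $\cX$ over $\cO$ of a complete intersection of dimension $n$, with special fiber $X$, and a map of differential graded algebras
\[
\theta\colon \textstyle\bigwedge^*\fh^\vee\to H^0(X,\Omega^*_X)
\]
that is injective in degrees $\leq n$.
\end{thm}

The hypothesis on $\cO$ holds for $\cO_K$ with $e\geq q$, and also for $k[\![t]\!]$. Different groups $H$ give the following consequences, in every dimension $n\geq 2$.

\begin{exam}[Breuil-Kisin cohomology]
Suppose $e\geq p^m$ with $m\geq 1$, and let $r\geq 1$. There is a smooth model $\cX$ over $\cO_K$ of a complete intersection of dimension $n$ such that
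\[
\dim_k H^j(R\Gamma_{\BK}(\cX)\otimes^L_{\fS}k)\geq\binom rj\quad(0\leq j\leq n),
\]
and $H^2_{\crys}(X/W(k))$ contains $W_m(k)^r$. If $n\geq 3$, then $H^3_{\BK}(\cX)$ contains $(\fS/(u,p^m))^r$ (Theorem \ref{BK}). So the gap in Example \ref{known}(1) is unbounded for complete intersections of a fixed dimension over a fixed field with $e=p$.
\end{exam}

\begin{exam}[Picard schemes]
A finite commutative group scheme over $k$ embeds in the Picard scheme of a smooth reduction of a complete intersection of dimension $n$ if and only if it is unipotent (Theorem \ref{Picard}). The group $\bZ/p$ already occurs for $e=p$. In view of Example \ref{known}(2), the vanishing of $\Pic^\tau_X$ remains undecided only for $e=p-1$.
\end{exam}

\begin{exam}[The Hodge-de Rham spectral sequence]
A smooth reduction of a complete intersection can have global $1$-forms that are not closed, and then it does not lift to $W_2(k)$ (Corollary \ref{nonclosed}).
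\end{exam}

The proof of Theorem \ref{main} has two steps:
\begin{itemize}
\item we construct a smooth \emph{set-theoretic} complete intersection $Z$ over $k$ that carries the required forms (Proposition \ref{Z});
\item we deform its equations so that the normalization of the total space is smooth, with special fiber a separable cover of $Z$ (Theorem \ref{model}).
\end{itemize}
The equations of $Z$ have the shape $w^q=f(\xi)$, where $f$ runs through invariants of $H$. This combines two classical ideas. One is the approximation of classifying spaces by representations, due to Godeaux, Serre \cite{Se} and Totaro \cite{To99}. The other is the use of Frobenius powers to produce set-theoretic complete intersections, as in \cite{Ha, CN}. The second step extends Mori's degeneration of a hypersurface to a multiple hypersurface. The new point is that the equations need only be powers \emph{locally}, after a change of generators that varies along $Z$.

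The scope of the paper is limited in two ways. The codimension of our complete intersections is large, and we do not know whether hypersurfaces with good reduction can behave like this. Also, the result concerns what the existing theory does; it does not address the larger problem of constructing a finite integral theory for varieties not known to have semistable reduction.

\subsection*{Notation}
Throughout, $k$ is algebraically closed of characteristic $p$, $W=W(k)$, and $q=p^m$ with $m\geq 1$. Points of $k$-schemes are closed points. For a vector $y=(y_i)$ we put $y^{[q]}=(y_i^q)$. A scheme over $\bF_p$ and its base change to $k$ are denoted by the same letter, and $F$ is its $k$-linear Frobenius endomorphism. A general element of a vector space is an element of a suitable nonempty Zariski open subset.

\section{$q$-thickenings}

\begin{defn}[$q$-thickenings]\label{thickening}
Let $P$ be a smooth $k$-scheme, $J\subset\cO_P$ an ideal, and $Z$ the reduced subscheme of $V(J)$, with ideal $I$. We call $J$ a \emph{$q$-thickening} of $Z$ of codimension $c$ if near every point of $Z$ there are functions $s=(s_1,\dots,s_a)$ and $y=(y_1,\dots,y_b)$, with $a+b=c$ and with linearly independent differentials, such that
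\[
J=(s,y^{[q]}).
\]
Then $I=(s,y)$, the scheme $Z$ is smooth of codimension $c$, and
\[
\cC=I/(J+I^2)
\]
is a locally free $\cO_Z$-module with local basis $y$.
\end{defn}

\begin{rem}\label{pullback}
If a map $P'\to P$ of smooth $k$-schemes is transversal to $Z$, then $J\cO_{P'}$ is a $q$-thickening of the inverse image of $Z$, and the formation of $\cC$ commutes with this pullback. Indeed, the differentials of $s$ and $y$ remain independent.
\end{rem}

\subsection{The thickening attached to a group}

\begin{const}\label{T}
Fix $H$ and $n$ as in Theorem \ref{main}. Lemma \ref{invariants} provides the following objects over $\bF_p$:
\begin{itemize}
\item a representation $V$ of $H$ and an open subset $U\subset V$, stable under $H$ and under scalars, whose complement has codimension $>n$;
\item homogeneous invariants $f=(f_1,\dots,f_c)$ of degrees $d_i\geq 1$ such that $f\colon U\to B$ is an $H$-torsor over a smooth locally closed subscheme $B\subset\bA^c$.
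\end{itemize}
Give the coordinate $w_i$ of $\bA^c$ the weight $d_i$. Choose finitely many weighted homogeneous generators $r_\beta\in\bF_p[w]$ of the ideal of the closure of $B$. Choose $q_0\geq p$ such that
\begin{equation}\label{q0}
q_0d_i\geq\deg r_\beta\quad\text{for all } i,\beta.
\end{equation}
For a split torus, Lemma \ref{invariants} gives $d_i=2$ and $\deg r_\beta=4$, so we take $q_0=p$.

Now let $q\geq q_0$. On $U\times\bA^c$ consider the functions
\[
\varphi_i(v,w)=w_i^q-f_i(v)\qquad(1\leq i\leq c),
\]
and put
\[
T=U\times_{B,F^m}B=\{(v,w)\in U\times B\mid f(v)=w^{[q]}\}.
\]
The projection $w\colon T\to B$ is an $H$-torsor, so $T$ is smooth. Since $F^m$ is bijective on points and $B$ is defined over $\bF_p$, the scheme $T$ is the reduced subscheme of $V(\varphi)\subset U\times\bA^c$.
\end{const}

\begin{lem}\label{universal}
The ideal $(\varphi_1,\dots,\varphi_c)$ is a $q$-thickening of $T$ of codimension $c$. The corresponding module $\cC$ is generated by the functions $r_\beta(w)$.
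\end{lem}

\begin{proof}
Let $(v_0,w_0)\in T$. Choose $y_1,\dots,y_b$ among the $r_\beta$ and $z_1,\dots,z_a$ among the coordinates so that $(y,z)\colon\bA^c\to\bA^c$ is \'etale at $w_0$ and $B=\{y=0\}$ near $w_0$. These polynomials have coefficients in $\bF_p$, so they have the same properties at $w_0^{[q]}=f(v_0)$.

The ideal $(\varphi)$ is the pullback of the ideal of the diagonal of $\bA^c\times\bA^c$ under $(w^{[q]},f(v))$. Near $(v_0,w_0)$ it is therefore generated by
\[
y(w^{[q]})-y(f(v))=y(w)^{[q]}\quad\text{and}\quad s:=z(w)^{[q]}-z(f(v)).
\]
The differentials $ds_i=-d(z_i\circ f)$ come from $U$. They are independent because $U\to B$ is smooth and $z$ is a system of \'etale coordinates on $B$. The differentials $dy_j(w)$ come from $\bA^c$ and are independent too. This proves both assertions.
\end{proof}

Write $G$ for the kernel of $F^m\colon H\to H$.

\begin{lem}[The torsor and its connection]\label{connection}
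\begin{enumerate}
\item The map $\tau\colon U\to T$, $v\mapsto(v^{[q]},f(v))$, is a $G$-torsor.
\item The differential of the projection $v\colon T\to U$ takes values in the tangent spaces of the $H$-orbits. So $dv=\vartheta\cdot v$ for a unique $\fh$-valued $1$-form $\vartheta$ on $T$.
\item \'Etale locally on $T$ there is a smooth map $h\colon T\to H$ such that $\tau$ is the pullback of $F^m\colon H\to H$ and $\vartheta=dh\cdot h^{-1}$.
\end{enumerate}
In particular, $\vartheta$ maps every tangent space of $T$ onto $\fh$, and it defines a map of differential graded algebras $\bigwedge^*\fh^\vee\to H^0(T,\Omega^*_T)$.
\end{lem}

\begin{proof}
Choose an \'etale cover $B_1\to B$ over $\bF_p$ and a trivialization $U\times_BB_1=H\times B_1$. Frobenius commutes with \'etale base change, so $T\times_{w,B}B_1=H\times B_1$. In these coordinates $\tau$ is $(h,x)\mapsto(F^mh,x)$, and the projection $v$ is $(h,x)\mapsto(h,F^mx)$. All the assertions follow, since $F^m$ has zero differential.
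\end{proof}

\subsection{Passage to projective space}
We call a pair consisting of a $G$-torsor and an $\fh$-valued $1$-form on a smooth $k$-scheme \emph{compatible} if, \'etale locally, it is the pullback of the pair $(F^m\colon H\to H,\ dh\cdot h^{-1})$ under some map to $H$. Such a pair gives a map $\theta$ of differential graded algebras from $\bigwedge^*\fh^\vee$ to global forms.

\begin{prop}\label{Z}
There are forms $\phi_1,\dots,\phi_c$ on $\bP^{n+c}_k$, of positive degrees $D_1,\dots,D_c$, with the following properties.
\begin{enumerate}
\item They generate a $q$-thickening of a smooth variety $Z$ of dimension $n$.
\item For every $i$, the forms of degree $D_i$ that vanish on $Z$ generate $\cC(D_i)$.
\item There is a compatible pair on $Z$ for which $\theta\colon\bigwedge^j\fh^\vee\to H^0(Z,\Omega_Z^j)$ is injective for all $j\leq n$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose linear maps $\lambda_1,\dots,\lambda_N\colon k^n\to\fh$, $N\geq 1$, such that
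\[
(\lambda_\nu^*)_\nu\colon\textstyle\bigwedge^j\fh^\vee\to\bigoplus_\nu\bigwedge^j(k^n)^\vee
\]
is injective for all $j\leq n$. For instance, take surjections onto the coordinate subspaces of dimension $\leq n$. Fix $\ell\geq 2N$. Let $\Gamma$ be the vector space of polynomial maps
\[
\gamma=(\xi,w)\colon\bA^{n+c+1}\to V\times\bA^c
\]
with $\xi$ homogeneous of degree $q\ell$ and $w_i$ homogeneous of degree $d_i\ell$. Put
\[
\phi_i=\varphi_i\circ\gamma=w_i^q-f_i(\xi),
\]
a form of degree $D_i=qd_i\ell$. We identify each standard chart of $\bP^{n+c}$ with a hyperplane $\{x_j=1\}$ of $\bA^{n+c+1}$, and write $\gamma_j=(\xi_j,w_j)$ for the restriction of $\gamma$. As all degrees are at least $2N$, the $1$-jets of $\gamma_j$ at any $N$ distinct points can be prescribed arbitrarily. We claim that a general $\gamma$ works.

(1) The locus $\{(v,w)\mid v\notin U,\ w^{[q]}=f(v)\}$ is finite over $V\setminus U$, so it has codimension $>n+c$ in $V\times\bA^c$. The charts have dimension $n+c$, so a general $\gamma_j$ misses this locus. Next fix a point $x$ of a chart. The condition $\gamma_j(x)\in T$ has codimension $c$ in $\Gamma$. Failure of transversality at $x$ says in addition that a $c\times(n+c)$ matrix has rank $<c$, which has codimension $n+1$. Since $c+n+1>n+c$, a general $\gamma_j$ is transversal to $T$ everywhere. Now apply Lemma \ref{universal} and Remark \ref{pullback}. The scheme $Z$ is nonempty and connected, being the support of a complete intersection of positive dimension.

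(2) By the same two references, $\cC$ is generated by the forms $r_\beta(w)$, which vanish on $Z$. Their degrees $\ell\deg r_\beta$ are at most $D_i$ by \eqref{q0}. Multiply them by monomials.

(3) Let $\bG_m$ act on $T$ with weights $q\ell$ and $d_i\ell$, and on the source $U$ of $\tau$ with weight $\ell$. Then $\gamma$ and $\tau$ are equivariant, and the action on $U$ commutes with $G$. So the pullback of $\tau$ to the punctured cone over $Z$ descends to a $G$-torsor on $Z$, which on the $j$-th chart is $\gamma_j^*\tau$. On the overlap of two charts we have $\xi_j=t^{q\ell}\xi_i$ for a unit $t$, whence $d\xi_j=t^{q\ell}d\xi_i$. By Lemma \ref{connection}(2), the forms $\gamma_j^*\vartheta$ glue. By Lemma \ref{connection}(3), we have obtained a compatible pair.

It remains to prove injectivity. Let $\Sigma$ be the scheme of tuples $(\gamma,z_1,\dots,z_N)$, where the $z_\nu$ are distinct points of the chart $\{x_0=1\}$ at which $\gamma_0$ meets $T$ transversally. The projection $\Sigma\to\Gamma$ is smooth, hence open. At each point of $\Sigma$, the form $\vartheta$ gives linear maps from the $n$-dimensional tangent spaces of $\gamma_0^{-1}(T)$ at the $z_\nu$ to $\fh$. The condition that pullback along these maps be jointly injective on $\bigwedge^j\fh^\vee$ for all $j\leq n$ is open on $\Sigma$. It holds somewhere: $\vartheta$ is surjective on tangent spaces, so we can prescribe transversal $1$-jets for which these maps are the $\lambda_\nu$. The image of this open set is a nonempty open subset of $\Gamma$, and on it $\theta$ is injective in degrees $\leq n$.
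\end{proof}

\section{The smooth model}
In this section $\cO$ is a complete discrete valuation ring with residue field $k$ and uniformizer $\pi$, and we assume $p\in\pi^q\cO$.

\begin{thm}\label{model}
Let $n\geq 1$. Let $\phi_1,\dots,\phi_c$ be forms of positive degrees $D_1,\dots,D_c$ on $\bP_k^{n+c}$ satisfying \textup{(1)} and \textup{(2)} of Proposition \ref{Z}. Then there are a smooth projective $\cO$-scheme $\cX$ and a finite map $\cX\to\bP^{n+c}_{\cO}$ such that
\begin{enumerate}
\item the generic fiber of $\cX$ maps isomorphically onto a complete intersection of multidegree $(D_1,\dots,D_c)$;
\item the special fiber $X$ is connected, and maps to $Z$ by a finite, flat, generically \'etale morphism.
\end{enumerate}
\end{thm}

\subsection{The deformation}
By assumption $\cO/\pi^q\cong k[\pi]/\pi^q$. Thus a form over $k$, or a function on an affine open subset of $\bP_k^{n+c}$, defines one over $\cO/\pi^q$. A tilde denotes any lift of the latter to $\cO$. Polynomial identities over $k$ then hold for the lifts modulo $\pi^q$.

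\begin{const}\label{deformation}
Let $\Pi$ be the $k$-vector space of tuples $(g,h)=(g_i,h_i)_{1\leq i\leq c}$, where $g_i$ and $h_i$ are forms of degree $D_i$ and $g_i$ vanishes on $Z$. Fix the lifts $\tilde\phi_i$. For $(g,h)\in\Pi$, let $\cX'\subset\bP_{\cO}^{n+c}$ be defined by
\[
\Phi_i=\tilde\phi_i-\pi^{q-1}\tilde g_i-\pi^q\tilde h_i\qquad(1\leq i\leq c).
\]
Its special fiber $V(\phi)$ has dimension $n$, so $\cX'$ is a flat family of complete intersections. Let $\mathcal I\subset\cO_{\cX'}$ be the ideal of $Z$. We define $\cX$ to be the relative spectrum over $\cX'$ of the subalgebra
\[
\cO_{\cX'}[\mathcal I/\pi]\subset\cO_{\cX'}[1/\pi].
\]
It is flat over $\cO$ and has the same generic fiber as $\cX'$.
\end{const}

To compute $\cX$, cover $Z$ by finitely many principal open subsets $P_0$ of the standard charts on which $s$ and $y$ of Definition \ref{thickening} exist. Both $\phi$ and $(s,y^{[q]})$ are minimal systems of generators of $J$ at every point of $Z$. After shrinking, there is therefore an invertible $c\times c$ matrix $Q$ on $P_0$ with
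\[
Q\phi=(s,y^{[q]}).
\]
Let $Q_1$ and $Q_2$ consist of its first $a$ and its last $b$ rows. Fix lifts of $Q$, $s$ and $y$. Since the entries of $Q_2g$ lie in $I$, there is a unique $b\times b$ matrix $L(g)$ of functions on $Z\cap P_0$ such that
\[
Q_2g=L(g)\,y\quad\text{in }\cC^{\oplus b}.
\]

\begin{lem}\label{local}
The map $\cX\to\cX'$ is finite. There is a vector $\kappa_0$ of functions on $Z\cap P_0$, independent of $(g,h)$, such that over each point $z\in Z\cap P_0$ the special fiber of $\cX$ is given by the $\cO_{Z,z}$-algebra
\begin{equation}\label{AS}
\cO_{Z,z}[Y_1,\dots,Y_b]\big/\big(Y^{[q]}-L(g)Y-\kappa_0-Q_2h\big).
\end{equation}
In particular, $X\to Z$ is finite and flat.
\end{lem}

\begin{proof}
Let $R$ be the local ring of $\bP_{\cO}^{n+c}$ at $z$. In this proof we drop the tildes on $s$ and $y$. Multiplying $\Phi$ by $\tilde Q$ shows that $\cX'$ is defined in $R$ by equations of the form
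\begin{align}
s&=\pi^{q-1}(L_1y+E_1s)+\pi^q\kappa_1,\label{first}\\
y^{[q]}&=\pi^{q-1}(Ly+Es)+\pi^q\kappa,\label{second}
\end{align}
for matrices $L_1,E_1,L,E$ and vectors $\kappa_1,\kappa$ over $R$. Here $L$ restricts to $L(g)$ on $Z$, and $\kappa$ restricts to $\kappa_0+Q_2h$. The term $\kappa_0$ comes from the error $\tilde Q_2\tilde\phi-y^{[q]}\in\pi^qR$, which does not depend on $(g,h)$. The error made in lifting the expression of $Q_2g$ in terms of $s$ and $y$ contributes a multiple of $\pi^{2q-1}$. As $2q-1>q$, it does not affect $\kappa$ modulo $\pi$.

Let $R'$ be the quotient of $R$ by \eqref{first}. Modulo $\pi$ these equations are $s=0$. So $R'$ is flat over $\cO$, and $(\pi,y)$ is a regular sequence in $R'$ with quotient $\cO_{Z,z}$. The matrix $1-\pi^{q-1}E_1$ is invertible, so the entries of $s$ lie in $\pi^{q-1}(\pi,y)R'$. Substituting into \eqref{second}, we may assume $E=0$, at the cost of changing $L$ and $\kappa$ by multiples of $\pi$. The local ring of $\cX'$ at $z$ is then
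\[
A=R'/(y^{[q]}-\pi^{q-1}Ly-\pi^q\kappa),
\]
and $\mathcal I_z=(\pi,y)$.

As $(\pi,y)$ is a regular sequence, $R'[y/\pi]=R'[Y]/(\pi Y-y)$. This ring is flat over $\cO$, with reduction $\cO_{Z,z}[Y]$. Put
\[
A'=R'[y/\pi]\big/(Y^{[q]}-LY-\kappa).
\]
The monomials in $Y$ with all exponents $<q$ generate $A'$ as an $R'$-module, because each relation lowers the total degree. The reduction $A'/\pi$ is the algebra \eqref{AS}. It is finite over the regular ring $\cO_{Z,z}$ and is defined by $b$ equations in $b$ variables. Hence the equations form a regular sequence and $A'/\pi$ is flat over $\cO_{Z,z}$. It follows that $\pi$ is a nonzerodivisor on $A'$. Since $A'[1/\pi]=A[1/\pi]$, we conclude that $A'=A[\mathcal I_z/\pi]$.

Thus the finitely generated algebra $\cO_{\cX'}[\mathcal I/\pi]$ is finite at every closed point of $\cX'$. It is therefore finite.
\end{proof}

\subsection{Proof of Theorem \ref{model}}
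We show that $X$ is smooth for general $(g,h)\in\Pi$. It suffices to work over one $Z\cap P_0$, and we may assume $b\geq 1$. Write $L=L(g)$ and $\kappa=\kappa_0+Q_2h$. By \eqref{AS} and the Jacobian criterion, a point $(z,Y)\in(Z\cap P_0)\times\bA^b$ is a singular point of $X$ only if there is a nonzero row vector $\lambda\in k^b$ with
\begin{equation}\label{singular}
\lambda L(z)=0,\qquad\kappa(z)=Y^{[q]}-L(z)Y,\qquad\lambda\big(d\kappa+(dL)Y\big)(z)=0.
\end{equation}

Fix $(z,Y,[\lambda])$. Then \eqref{singular} consists of $b+b+n$ affine linear conditions on $(g,h)$, and we claim they are independent. Since $Q$ is invertible, $\lambda Q_2(z)\neq 0$. Since the forms $g_i$ generate $\cC(D_i)$, the map $g\mapsto\lambda L(z)\in k^b$ is surjective. Once $g$ is fixed, the $1$-jet of $h$ along $Z$ at $z$ is arbitrary, and hence so is that of $\kappa$. This proves the claim.

The triples $(z,Y,[\lambda])$ form a variety of dimension $n+b+(b-1)$, which is less than $2b+n$. So for general $(g,h)$ the system \eqref{singular} has no solution, and $X$ is smooth. As $\cX$ is flat and projective over $\cO$, it is smooth over $\cO$.

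The generic fiber of $\cX$ is that of $\cX'$. It is a complete intersection of positive dimension, hence geometrically connected, and so $X$ is connected. Finally, fix a point $z$. The matrix $L(g)(z)$ is arbitrary, so it is invertible for general $g$. Then $X\to Z$ is \'etale over $z$, and hence generically \'etale. \qed

\begin{rem}
The smooth scheme $\cX$ is finite and birational over $\cX'$, so it is the normalization of $\cX'$. For $c=b=1$ we recover a degeneration of a hypersurface to a $q$-fold hypersurface, as in \cite{Mo}.
\end{rem}

\section{Differential forms and Picard schemes}

\begin{proof}[Proof of Theorem \ref{main}]
Take $q_0$ from Construction \ref{T}, and apply Theorem \ref{model} to the forms of Proposition \ref{Z}. Pull the compatible pair back from $Z$ to $X$. The map $X\to Z$ is a generically \'etale surjection of smooth varieties, so pullback is injective on global forms.
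\end{proof}

We shall use the additional information given by this proof: $\theta$ comes from a compatible pair on $X$, and $\cX$ maps to $\bP_{\cO}^{n+c}$.

\begin{cor}\label{nonclosed}
For every $n\geq 2$ there is a smooth model of a complete intersection of dimension $n$ over some $\cO_K$ whose special fiber $X$ has a global $1$-form that is not closed. The Hodge-de Rham spectral sequence of $X$ does not degenerate, and $X$ does not lift to $W_2(k)$.
\end{cor}

\begin{proof}
Take $H=\GL_2$. Its Lie algebra is not abelian, so $d\colon\fh^\vee\to\bigwedge^2\fh^\vee$ is nonzero, and $\theta$ is injective in degree $2$. On a smooth proper variety that lifts to $W_2(k)$, global $1$-forms are closed \cite[Corollaire 2.4]{DI}.
\end{proof}

\begin{thm}\label{Picard}
Let $n\geq 2$, and let $N$ be a finite commutative group scheme over $k$. The following are equivalent.
\begin{enumerate}
\item $N$ is unipotent.
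\item $N$ embeds in $\Pic_X$, where $X$ is the special fiber of a smooth model of a complete intersection of dimension $n$ over some $\cO_K$.
\end{enumerate}
\end{thm}

\begin{proof}
For a smooth projective variety $X$ over $k$ and a finite commutative group scheme $G'$ with Cartier dual $G'^\vee$, there is an isomorphism
\begin{equation}\label{duality}
H^1_{\mathrm{fl}}(X,G')\cong\Hom(G'^\vee,\Pic_X),
\end{equation}
functorial in $G'$ \cite[III.4.16]{Mi}.

Assume (2). The geometric generic fiber is simply connected and the specialization map on fundamental groups is surjective, so $X$ is simply connected. By \eqref{duality}, $\Pic_X$ contains no $\mu_r$ with $r>1$. Hence $N$ is unipotent.

Assume (1). Write $W_t[F^m]$ for the kernel of $F^m$ on the group scheme of Witt vectors of length $t$. There are $r$ and $t$ such that, for all large $m$, the group $N$ embeds in $(\bZ/p^m)^r\times W_m[F^t]^r$. The Cartier dual of the latter is
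\[
G=\mu_{p^m}^r\times W_t[F^m]^r;
\]
see \cite[Chapter III]{De} for both facts. This $G$ is the kernel of $F^m$ on $H=\bG_m^r\times W_t^r$. Apply Theorem \ref{main} to $H$, with $q=p^m$ large. The $G$-torsor on $X$ gives a map $G^\vee\to\Pic_X$, and we show that its kernel is trivial.

If not, the kernel contains $\bZ/p$ or $\alpha_p$. By \eqref{duality}, our torsor then becomes trivial after pushout along a surjection $\chi$ from $G$ to $\mu_p$ or to $\alpha_p$. In the first case, $\chi$ is the restriction of $\psi^{q/p}$ for a character $\psi\colon H\to\bG_m$ that is not divisible by $p$. In the second case, $\chi$ factors through the cokernel $\alpha_q^r$ of Verschiebung on $W_t[F^m]^r$. So it is the restriction of $\psi^{q/p}$, where $\psi\colon H\to\bG_a$ is a nonzero linear combination of the first Witt coordinates. Let $\psi'$ be obtained from $\psi$ by raising coefficients to the $q$-th power. In both cases its derivative is a nonzero element of $\fh^\vee$.

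\'Etale locally, our compatible pair comes from a map $h\colon X\to H$, and the pushout torsor is given by $x^p=\psi'(h)$. If it is trivial, then $\psi'(h)$ is a $p$-th power, so $d\psi'(h)=0$. But $d\log\psi'(h)$, respectively $d\psi'(h)$, is the image under $\theta$ of the derivative of $\psi'$. This contradicts the injectivity of $\theta$.
\end{proof}

\section{Breuil-Kisin cohomology}
Let $\cX$ be smooth and proper over $\cO_K$. Its canonical log structure is pulled back from the base, so its log differentials are the usual ones. By the Hodge-Tate comparison \cite[Theorem 5.3]{Ko}, the complex $R\Gamma_{\BK}(\cX)$ of \cite{Ko} is then that of \cite{BS, BMS2}. Let $C$ be the completed algebraic closure of $K$. We use the following properties, which are functorial in $\cX$; see \cite[Theorem 1.2]{BMS2} and \cite[Theorem 1.8, Proposition 4.3]{BMS1}.
\begin{enumerate}
\item[(a)] Up to a Frobenius twist, $R\Gamma_{\BK}(\cX)\otimes^L_{\fS}\fS/u$ is $R\Gamma_{\crys}(X/W)$.
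\item[(b)] There is a flat map $\fS\to W(C^\flat)$, faithfully flat over $\fS_{(p)}$, such that
\[
H^i_{\BK}(\cX)\otimes_{\fS}W(C^\flat)\cong H^i_{\et}(\cX_C,\bZ_p)\otimes_{\bZ_p}W(C^\flat).
\]
\item[(c)] Each $H^i_{\BK}(\cX)$ is a Breuil-Kisin module. In particular it becomes free after inverting $p$, and its double dual is a finite free Breuil-Kisin module.
\end{enumerate}
We also use that the \'etale realization of finite free Breuil-Kisin modules is fully faithful \cite[Proposition 2.1.12]{Ki}.

\begin{thm}\label{BK}
Let $n\geq 2$ and $r,m\geq 1$, and suppose $e\geq p^m$. There is a smooth model $\cX$ over $\cO_K$ of a complete intersection of dimension $n$ such that
\begin{enumerate}
\item $\dim_kH^j(R\Gamma_{\BK}(\cX)\otimes^L_{\fS}k)=\dim_kH^j_{\dR}(X/k)\geq\binom rj$ for $0\leq j\leq n$;
\item $H^2_{\crys}(X/W)$ contains $W_m(k)^r$;
\item if $n\geq 3$, then $H^3_{\BK}(\cX)$ contains $(\fS/(u,p^m))^r$.
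\end{enumerate}
\end{thm}

\begin{proof}
Apply Theorem \ref{main} to $H=\bG_m^r$ and $q=p^m$. \'Etale locally on $X$, the compatible pair is given by units $h_1,\dots,h_r$. The $\mu_q^r$-torsor determines them up to $q$-th powers. The global forms $\theta_i=d\log h_i$ have linearly independent products $\theta_I=\bigwedge_{i\in I}\theta_i$ for $|I|\leq n$.

(1) The equality follows from (a). The forms $\theta_I$ are closed and fixed by the Cartier operator. Suppose $\sum_{|I|=j}c_I\theta_I$ vanishes in $H^j_{\dR}(X/k)$. Then it is locally exact, so applying the Cartier operator gives $\sum c_I^{1/p}\theta_I=0$. Hence all $c_I$ are zero.

(2) The local sections $d\log[h_i]$ of the de Rham-Witt sheaf $W_m\Omega^1_X$ glue, because this sheaf is killed by $q$. They are closed, so they define classes in
\[
H^1(X,W_m\Omega_X^*)=H^1_{\crys}(X/W_m)
\]
by the comparison theorem of \cite{Il}. Their reductions in $H^1_{\dR}(X/k)$ are the $\theta_i$, which are independent by (1).

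The group $H^1_{\crys}(X/W)$ is torsionfree. Its rank is the first Betti number of the generic fiber, which is $0$. So it vanishes, and
\[
H^1_{\crys}(X/W_m)=H^2_{\crys}(X/W)[p^m].
\]
Under this identification, reduction to $H^1_{\dR}(X/k)=H^2_{\crys}(X/W)[p]$ is multiplication by $p^{m-1}$. Thus $p^{m-1}H^2_{\crys}(X/W)[p^m]$ has dimension at least $r$, which proves (2).

(3) Write $M^i=H^i_{\BK}(\cX)$. The \'etale cohomology of a complete intersection is torsionfree. By (b) and (c), the torsion submodule of $M^i$ therefore has finite length. By (a), up to a Frobenius twist there are exact sequences
\begin{equation}\label{UCT}
0\to M^i/u\to H^i_{\crys}(X/W)\to M^{i+1}[u]\to 0.
\end{equation}
For $i=1$ this gives $M^2[u]=0$. So $M^2$ is torsionfree and embeds in its double dual.

Consider the maps
\[
H^2_{\BK}(\bP^{n+c}_{\cO_K})\to M^2\hookrightarrow(M^2)^{\vee\vee}.
\]
The composite is a map of finite free Breuil-Kisin modules. As $n\geq 3$, it is an isomorphism on \'etale realizations, by (b) and the Lefschetz theorem for the generic fiber. By full faithfulness it is an isomorphism. Hence $M^2$ is free and $M^2/u$ is $p$-torsionfree. The sequence \eqref{UCT} for $i=2$ now embeds the torsion of $H^2_{\crys}(X/W)$ in $M^3[u]$, and (3) follows from (2).
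\end{proof}

\begin{rem}
For $n\geq 4$, a weak Lefschetz theorem would give
\[
H^3_{\BK}(\cX)=H^3_{\BK}(\bP^{n+c}_{\cO_K})=0.
\]
Instead this group is a nonzero module of finite length. Its length is unbounded for fixed $K$ with $e\geq p$, and the power of $p$ needed to kill it can grow at least like $\log_pe$.
\end{rem}

\appendix
\section{Complements on invariants}
The following is a variant of Totaro's approximation of classifying spaces \cite{To99} in which the quotient is quasi-affine.

\begin{lem}\label{invariants}
Let $H$ be a smooth affine group over $\bF_p$, and let $n\geq 1$. There are a representation $V$ of $H$, an open subset $U\subset V$ stable under $H$ and under scalars, and homogeneous invariants $f_1,\dots,f_c$ of positive degree, such that $V\setminus U$ has codimension $>n$ and $f\colon U\to\bA^c$ is an $H$-torsor over a smooth locally closed subscheme $B$.

If $H$ is a split torus, the $f_i$ can be taken of degree $2$, with the ideal of the closure of $B$ generated by quadrics.
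\end{lem}

\begin{proof}
First let $H=\GL_r$, and put $s=r+n$. Let $V$ be the space of pairs $(x,x')$ of an $r\times s$ and an $s\times r$ matrix, with the action $(hx,x'h^{-1})$. Let $U$ be the locus where both have rank $r$. Its complement has codimension $n+1$. The map $(x,x')\mapsto x'x$ is a Zariski locally trivial $\GL_r$-torsor over the smooth, locally closed variety of $s\times s$ matrices of rank $r$. For $r=1$, the ideal of the closure is generated by the $2\times2$ minors. Taking products settles the case where $H$ is a product of general linear groups, and proves the last assertion.

In general, embed $H$ in some $\GL_r$. By Chevalley's theorem, $H$ is the scheme-theoretic stabilizer of a line in a representation of $\GL_r$. Let $\chi$ be the character by which it acts on this line. The map $h\mapsto(h,\chi(h)^{-1})$ identifies $H$ with the stabilizer of a vector under $H'=\GL_r\times\bG_m$. So $H'/H$ is smooth and quasi-affine.

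Take $U\subset V$ and $U\to B'$ as above for $H'$. Then $B=U/H$ is a Zariski locally trivial bundle over $B'$ with fiber $H'/H$. It is therefore smooth and quasi-affine, and finitely many global functions immerse it in an affine space. The complement of $U$ has codimension at least $2$, so these functions are $H$-invariant polynomials on $V$. Their homogeneous components of positive degree are again invariant and still define an immersion. Take these for the $f_i$.
\end{proof}

\end{document}
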